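\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\CP}{\mathbb{C}P}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\sh}{\mathbf{sh}}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\lk}{lk}

\title[Shadows and symplectic mapping classes]{Pseudo-holomorphic shadows and symplectic mapping classes in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article, we show that the compactly supported symplectic mapping class group of a four-dimensional Weinstein manifold of finite type need not be finitely generated. Our main example is the complement of a smooth plane quartic. Adapting Moreno's holomorphic shadow, we foliate this surface by pseudo-holomorphic lines, and use the leaf space to attach to each symplectomorphism a loop in Teichm\"uller space which avoids the hyperelliptic locus. We prove that every homotopy class of such loops occurs. We also find infinitely many Lagrangian projective planes in this surface, no two related by a compactly supported symplectomorphism, and we give an infinite family of simply connected examples.
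\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns a finiteness question for the group $\pi_0\Symp_c(W)$ of compactly supported symplectic mapping classes of a Weinstein manifold $W$ of finite type. In dimension two this group is finitely generated, by classical work of Dehn. In dimension six it need not be, by a theorem of Keating and Smith \cite{KS}. We settle the case in between, by studying foliations by holomorphic curves and the structure inherited by their leaf spaces. We will:

\begin{enumerate}
\item Show that finite generation fails for the complement of a smooth quartic in $\CP^2$ (see Theorem \ref{thm:main});
\item Associate to every almost complex structure making the quartic holomorphic a \emph{shadow}, which is a marked Riemann surface of genus three, and show that it is never hyperelliptic;
\item Obtain in this way an invariant of symplectic mapping classes, and determine its image (see Theorem \ref{thm:lifting});
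\item Use the invariant to distinguish infinitely many orbits of Lagrangian projective planes (see Theorem \ref{thm:lagrangians});
\item Give infinitely many simply connected affine surfaces for which finite generation also fails (see Theorem \ref{thm:simplyconnected}).
\end{enumerate}

\textbf{Extended introduction.} The classical computations in dimension four all produce finitely generated groups. The group is trivial for $\mathbb C^2$ \cite{Gr}, infinite cyclic for $T^*S^2$ and $T^*\RP^2$ \cite{Se08,Ev}, and a braid group for the $A_n$ Milnor fibers \cite{Ev,Wu}. Hacking and Keating \cite{HK} found new families of mapping classes on mirrors of log Calabi--Yau surfaces, where finite generation is still expected \cite{KS}.

In the other direction, Sheridan and Smith \cite{SS} found K3 surfaces whose symplectic Torelli \emph{subgroup} is infinitely generated; see also \cite{Sm22}. The first infinitely generated symplectic mapping class group of a manifold of finite type is that of the conifold smoothing \cite{KS}, and Xie and Li \cite{XL} gave further examples. These are Stein manifolds of real dimension six, and the proofs use homological mirror symmetry. As far as we know, no four-dimensional Weinstein example was available. For smooth mapping class groups of $4$-manifolds, see \cite{Ba}.

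Our starting point is a construction of Moreno \cite{Mo}. He considers a contact $5$-manifold with an open book, foliates the circle of pages by planar holomorphic curves, and transfers geometric structures to the three-dimensional leaf space by averaging along the leaves. He calls the outcome the \emph{holomorphic shadow}, and uses it to study Reeb flows in the three-body problem. We use the same procedure to study the \emph{monodromy} of the open book.

Let $W$ be the complement of a quartic $C$, and let $\phi\in\Symp_c(W)$. The mapping torus of $\phi$ is a circle of copies of $W$, and we foliate each of them by the pseudo-holomorphic lines through a point of $C$. Each page then has a $2$-sphere of leaves, which acquires a complex structure by averaging. The quartic is a three-fold branched cover of this sphere, so we get a loop of trigonal Riemann surfaces of genus three. Such a surface cannot be hyperelliptic. The loop therefore has a linking number with each of the infinitely many components of the hyperelliptic locus in Teichm\"uller space. These numbers are our invariants.

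Two further ingredients have precedents. Detecting symplectomorphisms through their action on almost complex structures goes back to \cite{Gr,Kr,AM,Se08}. Viewing a pseudo-holomorphic curve as a branched cover of a space of rational curves is a standard device in the symplectic isotopy problem \cite{ST}.

\medskip

\textbf{Setup.} Let $X$ be a simply connected projective surface with complex structure $J_0$, and let $C\subset X$ be a smooth ample curve. Let $\omega$ be a K\"ahler form in the class $[C]$; we identify homology and cohomology classes by Poincar\'e duality. The affine surface $W=X\setminus C$ carries an exhausting K\"ahler potential for $\omega$ with no critical points near $C$. Its large sublevel sets are Stein domains, with a common completion $\widehat W$.

We write $G=\Symp_c(W,\omega)$, and view its elements as symplectomorphisms of $X$ which are the identity near $C$. Conjugation by the backward Liouville flow moves any compact support into a fixed sublevel set. Hence $\pi_0G=\pi_0\Symp_c(\widehat W)$, cf.\ \cite{Ev}, and our results apply equally to $\widehat W$.

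\medskip

\textbf{Statement of results.} Our main result is the following.

\begin{theorem}[infinite generation]\label{thm:main}
Let $W$ be the complement of a smooth quartic curve in $\CP^2$. Then $\pi_0\Symp_c(W)$ surjects onto a free abelian group of infinite rank. In particular, it is not finitely generated.
\end{theorem}

It is a consequence of a more precise statement. Let $\T$ be the Teichm\"uller space of the genus three surface $C$, and let $\T^\circ\subset \T$ be the set of non-hyperelliptic points.

\begin{theorem}[loop lifting theorem]\label{thm:lifting}
For $W$ as above, the shadow construction defines a surjective homomorphism
$$
\sh:\pi_0\Symp_c(W)\longrightarrow \pi_1(\T^\circ).
$$
\end{theorem}

\begin{remark}
Harris \cite{Ha}, in his study of the monodromy of algebraic plane quartics, showed that $\pi_1(\T^\circ)$ is free of infinite rank. Combined with his result, Theorem \ref{thm:lifting} shows that $\pi_0\Symp_c(W)$ retracts onto such a free group. Our proofs do not use this fact.
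\end{remark}

\textbf{Lagrangian applications.} Keating and Smith also answered a question sometimes attributed to Fukaya, by exhibiting infinitely many $\Symp_c$-orbits of Lagrangian spheres in dimension six. The shadow gives a four-dimensional counterpart, with projective planes in place of spheres.

\begin{theorem}[infinitely many orbits]\label{thm:lagrangians}
The complement $W$ of a smooth plane quartic contains infinitely many Lagrangian embedded copies of $\RP^2$, no two of which are related by an element of $\Symp_c(W)$.
\end{theorem}

\textbf{Simply connected examples.} The surface above has fundamental group $\Z/4$. For $d\geq 4$, blow up $\CP^2$ at a point of a smooth curve of degree $d$. Let $C_d$ be the proper transform of the curve, which is ample, and let $W_d$ be its complement.

\begin{theorem}[simply connected examples]\label{thm:simplyconnected}
For every $d\geq 4$, the affine surface $W_d$ is simply connected, with $b_2=(d-1)(d-2)+1$. There is a surjective homomorphism
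$$
\pi_0\Symp_c(W_d)\longrightarrow [\pi_1(C_d),\pi_1(C_d)].
$$
The target is free of infinite rank, so the homomorphism splits and $\pi_0\Symp_c(W_d)$ is not finitely generated.
\end{theorem}

The mapping classes here come from moving the center of the blow-up along the curve. Related constructions appear in \cite{Wu,Sm23}.

\section{Shadows on moduli spaces}\label{sec:shadows}

Let $(X,\omega,C)$ be as in the setup. We denote by $\J$ the space of $\omega$-compatible almost complex structures on $X$ which preserve $TC$. It contains $J_0$, it is contractible, and $G$ acts on it by push-forward.

\smallskip

\textbf{From almost complex structures to mapping classes.} The following formal remark will be used twice.

\begin{lemma}\label{lem:formal}
Let $\sigma:\J\to B$ be a $G$-invariant map to a topological space, continuous along smooth finite-dimensional families. For $\phi\in G$, choose a smooth path $J_t$ in $\J$ from $J_0$ to $\phi_*J_0$. Then $\phi\mapsto[\sigma(J_t)]$ defines a homomorphism $\pi_0G\to\pi_1(B,\sigma(J_0))$.
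\end{lemma}

\begin{proof}
The path $\sigma(J_t)$ is closed, by invariance. Its class does not depend on $J_t$, because $\J$ is contractible. It does not change under an isotopy $\phi_s$ in $G$, because $\sigma((\phi_s)_*J_0)$ is constant. If $J_t$ and $J_t'$ are paths for $\phi$ and $\phi'$, then $J_t$ followed by $\phi_*J_t'$ is a path for $\phi\phi'$, and $\sigma(\phi_*J_t')=\sigma(J_t')$.
\end{proof}

For the rest of this section, $X=\CP^2$ and $C$ is a smooth quartic. We fix a point $p\in C$, and write $j_0=J_0\vert_{TC}$.

\smallskip

\textbf{The foliation by lines.} Let $J\in\J$. A \emph{$J$-line} is a $J$-holomorphic sphere of degree one. We use the following facts, due to Gromov \cite[\S 2.4]{Gr}; see also \cite{MS12,We}.

\begin{itemize}
\item Every $J$-line is embedded and Fredholm regular. Two distinct $J$-lines meet exactly once, transversely, and two distinct points lie on exactly one $J$-line.
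\item The $J$-lines through $p$ form a smooth $2$-sphere $\M_J$. They are the fibers of a smooth submersion $\pi_J:X\setminus\{p\}\to\M_J$. These objects vary smoothly when $J$ varies in a smooth family.
\item For $u\in\M_J$, the tangent space $T_u\M_J$ consists of the sections $\eta$ of the normal bundle $N_u$ with $\mathbf D^N_u\eta=0$ and $\eta(p)=0$. Here $\mathbf D^N_u$ is the normal linearized Cauchy--Riemann operator.
\end{itemize}

The bundle $N_u$ has degree one. By the similarity principle, a non-zero $\eta\in T_u\M_J$ has a simple zero at $p$ and no other zeros. For $x\in u\setminus\{p\}$, evaluation at $x$ is therefore an isomorphism
$$
ev_x:T_u\M_J\longrightarrow N_u\vert_x .
$$
Its inverse is induced by $d_x\pi_J$. We obtain a complex structure $j_x=ev_x^{-1}\circ J\circ ev_x$ on the plane $T_u\M_J$, which in general depends on $x$.

We need to control $j_x$ as $x\to p$. Choose a holomorphic coordinate $z=re^{i\theta}$ on $u$ centered at $p$, and a complex trivialization of $N_u$ near $p$. The equation for $\eta$ reads $\bar\partial\eta+A\eta=0$, with $A$ real linear. Since $\eta(0)=0$, we have $\bar\partial\eta(0)=0$, and so
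$$
\eta(z)=a(\eta)\,z+O(|z|^2).
$$
The real linear map $a:T_u\M_J\to\mathbb C$ is an isomorphism, because the zero is simple. The structure $j_x$ is the pull-back of $i$ under $\eta\mapsto\eta(z)/z$. This map is smooth in $(r,\theta)$ up to $r=0$, where it equals $a$. Hence $j_x$ extends smoothly to the compact surface obtained from $u$ by replacing $p$ with its circle of directions. The extension is also smooth in $u$, and in $J$ along smooth families.

\smallskip

\textbf{The complex structure on the leaf space.} As in \cite{Mo}, we now average along the leaves. Set
$$
\bar\jmath_u=\int_{x\in u}j_x\;\omega\ \in\ \mathrm{End}(T_u\M_J),\qquad j_\M\vert_u=\frac{\bar\jmath_u}{\sqrt{\det\bar\jmath_u}}.
$$
To see that this makes sense, note that all the $j_x$ induce the same orientation, since $u\setminus\{p\}$ is connected. If $\Omega$ is a positive area form on $T_u\M_J$, each $\Omega(\cdot,j_x\cdot)$ is symmetric and positive definite. Then so is $\Omega(\cdot,\bar\jmath_u\cdot)$. Thus $\bar\jmath_u$ has trace zero and positive determinant, and $j_\M$ is a smooth complex structure on $\M_J$. In particular $(\M_J,j_\M)\cong\CP^1$.

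By the previous paragraph and compactness, the dilatation of $j_x$ with respect to $j_\M$ is bounded. The bound is uniform in $x$, in $u$, and in $J$ ranging over a compact smooth family.

\smallskip

\textbf{The shadow.} We now compare $C$ with the leaf space, through the map
$$
f_J=\pi_J\vert_{C\setminus\{p\}}:C\setminus\{p\}\longrightarrow\M_J .
$$
We use two standard facts about quasiconformal maps; see \cite[Ch.\ 5]{AIM} and \cite[Ch.\ 4]{IT}.

\begin{enumerate}
\item[(Q1)] Let $f$ be a non-constant smooth map between connected Riemann surfaces, with $|\bar\partial f|\leq k|\partial f|$ for some $k<1$. Then $df\neq0$ almost everywhere, and $f$ is holomorphic for the conformal structure defined by the Beltrami differential $\bar\partial f/\partial f$.
\item[(Q2)] If Beltrami differentials $\mu_n$ on $(C,j_0)$ satisfy $\Vert\mu_n\Vert_\infty\leq k<1$ and converge almost everywhere to $\mu$, then $[\mu_n]\to[\mu]$ in $\T$.
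\end{enumerate}

Let $x\in C\setminus\{p\}$ and $u=\pi_J(x)$. The differential $d_xf_J$ is the composition of the projection $T_xC\to N_u\vert_x$ with $ev_x^{-1}$. Since $C$ is $J$-holomorphic, it is complex linear as a map
$$
(T_xC,J)\longrightarrow(T_u\M_J,j_x).
$$
Now $J\vert_{TC}$ has bounded dilatation with respect to $j_0$, and $j_x$ has bounded dilatation with respect to $j_\M$. So $f_J$ satisfies the inequality in (Q1) for the structures $j_0$ and $j_\M$, with a constant $k$ which is uniform over compact smooth families. It is non-constant, as $C$ is not a line. Let $\mu_J$ be its Beltrami differential.

\begin{definition}
The \emph{shadow} of $J\in\J$ is the point $\sigma(J)=[\mu_J]\in\T$.
\end{definition}

\begin{proposition}\label{prop:shadow}
The shadow has the following properties.
\begin{enumerate}
\item It is continuous along smooth finite-dimensional families.
\item If a symplectomorphism $\psi$ of $X$ preserves $C$ and fixes $p$, then $\sigma(\psi_*J)=(\psi\vert_C)_*\sigma(J)$. In particular, $\sigma$ is $G$-invariant.
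\item If $(X,J)$ is biholomorphic to $\CP^2$, then $\sigma(J)=[J\vert_{TC}]$.
\item For every $J\in\J$, we have $\sigma(J)\in\T^\circ$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $J_n\to J$ within a smooth family. At every point where $df_J\neq0$ we have $\mu_{J_n}\to\mu_J$. These points have full measure by (Q1). The bound $k$ is uniform, so (Q2) applies.

(2) The map $\psi$ takes $J$-lines through $p$ to $\psi_*J$-lines through $p$, and preserves the area forms used in the average. It therefore induces a biholomorphism $\bar\psi:\M_J\to\M_{\psi_*J}$, and $f_{\psi_*J}\circ\psi=\bar\psi\circ f_J$.

(3) Here $\pi_J$ is an ordinary linear projection. So $j_x$ does not depend on $x$, and $f_J$ is holomorphic for $J\vert_{TC}$ and $j_\M$.

(4) Let $S$ be the closed Riemann surface defined by $\mu_J$. By (Q1), $f_J$ is holomorphic on $S\setminus\{p\}$. A $J$-line through $p$ has intersection number $4$ with $C$. By positivity of intersections, it meets $C\setminus\{p\}$ in at most three points. By Picard's theorem, $f_J$ extends to a holomorphic map $S\to\CP^1$.

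At most one $J$-line through $p$ is tangent to $C$ at $p$. Choose $u\in\M_J$ different from this line and from $f_J(p)$, and such that $u$ is a regular value of the smooth map $f_J$ on $C\setminus\{p\}$. Then $u$ meets $C$ transversely, at $p$ and at exactly three other points. Near each of these three points, $f_J$ is a local diffeomorphism. So $f_J$ has degree three.

We conclude with the Castelnuovo--Severi argument. Suppose that $S$ also had a map $g$ of degree two to $\CP^1$. The degree of $(f_J,g):S\to\CP^1\times\CP^1$ onto its image divides both $3$ and $2$. So $S$ would be birational to a curve of bidegree $(3,2)$. Such a curve has arithmetic genus $2$, whereas $S$ has genus $3$.
\end{proof}

Lemma \ref{lem:formal} now provides the homomorphism $\sh:\pi_0G\to\pi_1(\T^\circ,[j_0])$.

\smallskip

\textbf{The hyperelliptic locus.} We recall some facts which can be found in \cite{FM,IT}. The space $\T$ is a contractible complex manifold of dimension six. The mapping class group of $C$ acts on it holomorphically and properly discontinuously. Let $I$ be the set of mapping classes of hyperelliptic involutions. The fixed set $\HH_\iota$ of $\iota\in I$ is a copy of the Teichm\"uller space of a sphere with eight marked points, and so is a closed connected complex hypersurface. A Riemann surface of genus three has at most one hyperelliptic involution. Hence the $\HH_\iota$ are disjoint. They form a locally finite family, whose union is $\T\setminus\T^\circ$. In particular $\T^\circ$ is connected.

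\begin{lemma}\label{lem:homology}
The linking numbers $\lk_\iota$ with the $\HH_\iota$ give an isomorphism $H_1(\T^\circ;\Z)\cong\bigoplus_{\iota\in I}\Z$. Every element of $I$ has infinitely many conjugates.
\end{lemma}

\begin{proof}
Contractibility of $\T$ and the Thom isomorphism give
$$
H_1(\T^\circ)\cong H_2(\T,\T^\circ)\cong H_0\Big(\bigsqcup_{\iota\in I}\HH_\iota\Big).
$$
For the second claim, note that a hyperelliptic involution $\iota$ in genus three exchanges two non-isotopic curves $c$ and $c'$. These are the lifts of a curve in the quotient sphere with four branch points on each side. Let $t_c$ be the Dehn twist along $c$. For $n\neq0$ we have $\iota t_c^n\iota^{-1}=t_{c'}^n\neq t_c^n$. So the conjugates $t_c^n\iota t_c^{-n}$, $n\in\Z$, are distinct.
\end{proof}

\textbf{Proof of the lifting theorem.} To produce symplectomorphisms we use loops of algebraic curves. The monodromy of such a loop need not have compact support in $W$. The next proposition, proved in Appendix \ref{app}, gives a condition under which this can be arranged.

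\begin{proposition}\label{prop:straighten}
Let $(X,\omega,C)$ be as in the setup, with $C$ of genus at least two and $H^1(W;\R)=0$. Let $i:C\times S^1\to X$ be a smooth loop of embeddings $i_t$ whose images are complex curves, with $i_0$ the inclusion. Suppose that
$$
i^*[C]\in H^2(C\times S^1;\Z)\quad\text{is pulled back from }C.
$$
Then, after reparametrizing the loop, there is a smooth path $\Phi_t$ of symplectomorphisms of $X$, with $\Phi_0=\mathrm{id}$ and $\Phi_1\in G$, such that
$$
\Phi_t\vert_C=i_t\circ h_t
$$
for a contractible loop $h_t$ in $\Diff(C)$ based at the identity.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:lifting}]
Take a smooth loop in $\T^\circ$ based at $[j_0]$. The space of complex structures on $C$ is a bundle over $\T$ with contractible fiber \cite{EE}. So the loop lifts to a smooth loop $j_t$ of complex structures based at $j_0$.

Let $K_t$ be the canonical bundle of $(C,j_t)$. The spaces $H^0(K_t)$ form a complex vector bundle of rank three over $S^1$, which is trivial. Choose a frame which, at $t=0$, consists of the coordinate sections of $\mathcal O(1)\vert_C\cong K_0$. Since $j_t$ is not hyperelliptic, the frame defines a loop of holomorphic embeddings $i_t:(C,j_t)\to\CP^2$, whose images are smooth quartics. The map $i_0$ is the inclusion.

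By construction, $i^*\mathcal O(1)$ is the line bundle over $C\times S^1$ formed by the $K_t$. As an oriented plane bundle, $K_t$ does not depend on $t$. Hence $i^*[C]=4\,i^*c_1(\mathcal O(1))$ is pulled back from $C$. Also $\pi_1(W)=\Z/4$, so Proposition \ref{prop:straighten} applies.

The structures $J_t=\Phi_t^*J_0$ lie in $\J$, and join $J_0$ to $(\Phi_1^{-1})_*J_0$. Each $(X,J_t)$ is biholomorphic to $\CP^2$. By Proposition \ref{prop:shadow}(3),
$$
\sigma(J_t)=[h_t^*j_t]=[j_t].
$$
So $\sh(\Phi_1^{-1})$ is the class of the given loop.
\end{proof}

Theorem \ref{thm:main} follows by composing $\sh$ with the abelianization map and applying Lemma \ref{lem:homology}.

\section{Lagrangian planes and exceptional spheres}

We keep the notation of Section \ref{sec:shadows}, with $W$ the complement of a quartic, until the proof of Theorem \ref{thm:lagrangians} is complete.

\smallskip

\textbf{Twists along projective planes.} Let $L\subset W$ be a Lagrangian $\RP^2$. Identify a neighborhood of $L$ with a neighborhood of the zero section in $T^*\RP^2$. Let $\rho$ be the norm function of a round metric, scaled so that its Hamiltonian flow has minimal period one away from the zero section. For small $\delta>0$, choose a function $\chi$ with $\chi'=0$ near $0$ and $\chi'=1$ on $[\delta,\infty)$. The time-one flow of $\chi(\rho)$ is the identity on $\{\rho\geq\delta\}$, and so defines an element of $G$. This is the twist $\tau_L$ of \cite{Se00}.

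Since $\Diff(\RP^2)$ is connected, the class of $\tau_L$ in $\pi_0G$ depends only on $L$. For any symplectomorphism $\psi$ of $X$ preserving $C$, we have $\tau_{\psi(L)}=\psi\tau_L\psi^{-1}$ in $\pi_0G$. It follows that the homology class
$$
\ell(L)=[\sh(\tau_L)]\in H_1(\T^\circ)=\bigoplus_{\iota\in I}\Z
$$
depends only on the $G$-orbit of $L$. We will show by a symmetry argument that it takes infinitely many values.

\begin{lemma}\label{lem:odd}
Let $\psi$ be a symplectomorphism of $X$ which preserves $C$ and fixes $p$. Suppose that $\psi\vert_C$ represents $\iota\in I$, and that $\psi^2\in G$. Then $\lk_\iota(\sh(\psi^2))$ is odd.
\end{lemma}

\begin{proof}
Join $J_0$ to $\psi_*J_0$ by a path $J_t$, and continue by $\psi_*J_t$. Put $\gamma=\sigma(J_t)$. By Proposition \ref{prop:shadow}(2), the path $\gamma$ joins a point $y$ to $\iota y$, and $\sh(\psi^2)$ is represented by the cycle $\gamma+\iota\gamma$.

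The involution $\iota$ acts by $-1$ on the normal line of its fixed set $\HH_\iota$. So there is a half-meridian $\gamma'$ in $\T^\circ$, from a point $y'$ to $\iota y'$, with $\lk_\iota(\gamma'+\iota\gamma')=1$. Choose a path $\beta$ in $\T^\circ$ from $y$ to $y'$. Then $z=\gamma+\iota\beta-\gamma'-\beta$ is a cycle, and
$$
(\gamma+\iota\gamma)-(\gamma'+\iota\gamma')=z+\iota z .
$$
Since $\iota$ is holomorphic, it preserves $\lk_\iota$. Hence $\lk_\iota(\gamma+\iota\gamma)=1+2\lk_\iota(z)$.
\end{proof}

\begin{lemma}\label{lem:model}
There are a Lagrangian projective plane $L\subset W$ and a symplectomorphism $\psi$ as in Lemma \ref{lem:odd}, such that $\psi^2=\tau_L$.
\end{lemma}

\begin{proof}
The projective plane $\CP^2$ is the symplectic cut of $T^*\RP^2$ along a level set of $\rho$ \cite{Bi,Au}. The level set collapses to a conic $Q$. The complement of the zero section $L_0$ is a standard symplectic disk bundle in the normal bundle $\nu$ of $Q$, which has degree four. The flow of $\rho$ rotates the disks. The symplectic form tames the holomorphic structure on $\nu$ defined by its Hermitian connection.

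Choose a small holomorphic section $s$ of $\nu^{\otimes2}$ with eight simple zeros, and set
$$
C'=\{w\in\nu: w^{\otimes2}=s\}.
$$
This is a connected symplectic surface of genus three and degree four, disjoint from $L_0$. Take $\delta$ so small that $\rho>\delta$ on $C'$. Let $\psi_0$ be the time-$\frac12$ flow of $\chi(\rho)$, which is a symplectomorphism of $\CP^2$. Near $C'$ it is the map $w\mapsto-w$. So it restricts to a hyperelliptic involution of $C'$, and $\psi_0^2=\tau_{L_0}$.

Every connected symplectic surface in $\CP^2$ of degree at most $17$ is isotopic, through symplectic surfaces, to a smooth algebraic curve \cite{ST}. Smooth quartics form a connected family. By Lemma \ref{lem:extension}, there is thus a symplectomorphism $\Theta$ taking $C'$ to $C$. By part (2) of that lemma, we may assume that it takes a fixed point of $\psi_0\vert_{C'}$ to $p$. Set $L=\Theta(L_0)$ and $\psi=\Theta\psi_0\Theta^{-1}$.
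\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lagrangians}]
We first realize every orientation-preserving diffeomorphism $g$ of $C$, up to isotopy, by a symplectomorphism of $X$. As $\T^\circ$ is connected, there is a path of non-hyperelliptic complex structures from $j_0$ to $g^*j_0$. As in the proof of Theorem \ref{thm:lifting}, it gives a path of canonical embeddings $i_t$. Since $GL_3(\mathbb C)$ is connected, we may choose the frames so that $i_0$ is the inclusion and $i_1=i_0\circ g$. Lemma \ref{lem:extension}(1) yields a symplectomorphism $\Theta_g$ preserving $C$, whose restriction to $C$ is isotopic to $g$. By Lemma \ref{lem:extension}(2), we may assume that it fixes $p$.

Let $L$ and $\psi$ be as in Lemma \ref{lem:model}, let $\iota$ be the class of $\psi\vert_C$, and set $L_g=\Theta_g(L)$. Applying Lemma \ref{lem:odd} to $\Theta_g\psi\Theta_g^{-1}$, we see that the coordinate of $\ell(L_g)$ indexed by $g\iota g^{-1}$ is odd.

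Each $\ell(L_g)$ has only finitely many non-zero coordinates, while $\iota$ has infinitely many conjugates by Lemma \ref{lem:homology}. So the $\ell(L_g)$ take infinitely many values, and the $L_g$ lie in infinitely many $G$-orbits.
\end{proof}

\textbf{The trace of an exceptional sphere.} From now on, $X$ is the blow-up of $\CP^2$ at a point $q$ of a smooth curve of degree $d\geq4$, and $C=C_d$. We identify $C$ with the plane curve, so that $C$ meets the exceptional sphere at $q$. Let $H$ be the class of a line and $E$ that of the exceptional sphere. Then
$$
[\omega]=[C]=dH-E,\qquad c_1(X)=3H-E .
$$
The exceptional sphere is the leaf space of the pencil of lines through $q$, placed inside $X$ as a section. In this case it is enough to record where this section meets $C$.

The class $E$ has area one, the least positive value of $[\omega]$ on integral classes. So curves in this class cannot bubble. For every $J\in\J$, it is therefore represented by a unique $J$-holomorphic sphere $E_J$, which is embedded, regular, and varies smoothly with $J$ \cite{MS12,We}. Since $E\cdot C=1$, this sphere meets $C$ transversely at a single point $e(J)$.

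Every $\phi\in G$ preserves $[C]$ and $c_1(X)$. These span $H^2(X;\mathbb Q)$ because $d\neq3$, so $\phi$ preserves $E$. Hence $E_{\phi_*J}=\phi(E_J)$, and the map $e:\J\to C$ is $G$-invariant. By Lemma \ref{lem:formal}, we obtain a homomorphism
$$
e_*:\pi_0G\longrightarrow\pi_1(C,q).
$$

\begin{proof}[Proof of Theorem \ref{thm:simplyconnected}]
The complement of a smooth plane curve has cyclic fundamental group, generated by a meridian. This group surjects onto $\pi_1(W_d)$. In $W_d$, a meridian of $C$ bounds a disk in the exceptional sphere. So $W_d$ is simply connected. It has the homotopy type of a $2$-complex and Euler characteristic $4-\chi(C)$, which gives the stated value of $b_2$.

The commutator subgroup of $\pi_1(C)$ is non-trivial, normal and of infinite index. As $C$ has genus at least three, it is free of infinite rank. We show that it is the image of $e_*$. We use the following observation: for a loop $c$ in $C$, the class in $H^2(C\times S^1;\Z)$ dual to the graph of $c$ is pulled back from $C$ if and only if $c$ is null-homologous.

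\emph{The image lies in the commutator subgroup.} Let $\phi\in G$, let $J_t$ join $J_0$ to $\phi_*J_0$, and let
$$
T=X\times[0,1]\,/\,(x,0)\sim(\phi(x),1).
$$
The mapping torus $T$ contains $\mathcal C=C\times S^1$, and the $3$-cycle $\mathcal E$ swept out by the spheres $E_{J_t}$. They meet transversely along the graph of the loop $e(J_t)$.

Since $H^1(X)=0$, the Wang sequence shows that restriction $H^2(T;\mathbb Q)\to H^2(X;\mathbb Q)$ is injective. So $[\mathcal E]$ is a rational combination of $[\mathcal C]$ and the first Chern class of the vertical tangent bundle. Because $\phi$ is the identity near $C$, both of these restrict on $\mathcal C$ to classes pulled back from $C$. The same then holds for $[\mathcal E]$. As $H_1(C)$ is torsion-free, the loop $e(J_t)$ is null-homologous.

\emph{Every null-homologous loop occurs.} Let $c$ be a smooth null-homologous loop in $C$ based at $q$. The fibration $U(3)\to\CP^2$, $g\mapsto g(q)$, has connected fibers. So there is a smooth loop $g_t\in U(3)$ with $g_0=\mathrm{id}$ and $g_t(q)=c(t)$. Let $i_t:C\to X$ be the lift of $g_t^{-1}\vert_C$ to the blow-up. This is a smooth loop of holomorphic embeddings, and $i_t(C)$ meets the exceptional sphere transversely at $i_t(c(t))$.

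The class $i^*H$ is pulled back from $C$, since $U(3)$ acts on $\mathcal O(1)$. The class $i^*E$ is dual to the graph of $c$, so it is pulled back from $C$ too. Hence Proposition \ref{prop:straighten} applies. For $J_t=\Phi_t^*J_0$ we have $E_{J_t}=\Phi_t^{-1}(E_{J_0})$, and so
$$
e(J_t)=h_t^{-1}(c(t)).
$$
The loop $h_t$ is contractible, and therefore $e_*(\Phi_1^{-1})=[c]$.
\end{proof}

\textbf{Discussion and outlook.} We have determined the images of $\sh$ and $e_*$, but not their kernels. For the quartic, the fibered twist around $C$ lies in the kernel of $\sh$. Indeed, it is isotopic to the identity through symplectomorphisms of $X$ which fix $C$ pointwise, and Proposition \ref{prop:shadow}(2) applies. It would be interesting to know whether it generates the kernel.

The shadow can be defined for plane curves of every degree $d\geq4$, and is then a Riemann surface with a map of degree $d-1$ to $\CP^1$. For $d\geq5$ the hyperelliptic locus is no longer a hypersurface, so linking numbers are not available. We do not know whether finite generation fails for the complements of these curves in $\CP^2$ itself. Finally, Theorem \ref{thm:lagrangians} concerns projective planes only. We have not settled the corresponding four-dimensional question for Lagrangian spheres.

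\appendix

\section{Straightening along the divisor}\label{app}

In this appendix we prove Proposition \ref{prop:straighten}, using standard Moser-type arguments \cite{MS17}. We identify the normal bundle of a symplectic surface with the symplectic orthogonal of its tangent bundle.

\begin{lemma}\label{lem:extension}
Let $C_t$, $t\in[0,1]$, be a smooth family of closed symplectic surfaces in $X$.
\begin{enumerate}
\item There is a Hamiltonian isotopy $\Phi_t$ of $X$ with $\Phi_t(C_0)=C_t$.
\item Every Hamiltonian isotopy of $C_0$ extends to a Hamiltonian isotopy of $X$. In particular, any point of a connected $C_0$ can be moved to any other in this way.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $v_t$ be the normal velocity of $C_t$. The $1$-form $\omega(v_t,\cdot)$ along $C_t$ vanishes on $TC_t$. So there are Hamiltonians vanishing on $C_t$ whose vector fields equal $v_t$ along $C_t$. For (2), extend the Hamiltonians so that their differentials vanish on the normal bundle of $C_0$.
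\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:straighten}]
Let $\nu$ be the normal bundle of $C$. We proceed in three steps.

\smallskip

\emph{Step 1: the monodromy.} By Lemma \ref{lem:extension}(1), there is a Hamiltonian isotopy $\Phi_t$ with $\Phi_t(C)=i_t(C)$. Put $k_t=i_t^{-1}\circ\Phi_t\in\Diff(C)$ and $\psi=\Phi_1$, so that $\psi\vert_C=k_1$.

The normal bundles of the $i_t$ form an oriented plane bundle over $C\times S^1$. Since $H^2(X\times S^1)=H^2(X)$, its Euler class is $i^*[C]$. By hypothesis, it is therefore isomorphic to the pull-back of $\nu$, and we may take the isomorphism to be the identity at $t=0$. The normal derivatives of the $\Phi_t$ then give a path $A_t$ of orientation-preserving automorphisms of $\nu$. It covers $k_t$, and joins the identity to $d\psi\vert_\nu$.

It suffices to join $\psi$ to an element of $G$ through symplectomorphisms preserving $C$. Indeed, append such a path to $\Phi_t$, keeping $i_t$ constant meanwhile. Then $h_t=i_t^{-1}\circ\Phi_t$ becomes a loop in $\Diff(C)$. This loop is contractible, because the identity component of $\Diff(C)$ is contractible in genus at least two \cite{EE}.

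\smallskip

\emph{Step 2: fixing $C$ pointwise.} By Moser's argument, we may deform $k_t$, with fixed endpoints, to a path of area-preserving diffeomorphisms. We deform $A_t$ along with it. We claim that this path has zero flux.

Let $c(s)$ be a loop in $C$, and let $v(s)$ be a nowhere vanishing section of $\nu$ along it. Fix a tubular neighborhood $\exp:\nu\to X$. For small $\epsilon>0$, the cylinder
$$
(s,t)\longmapsto\exp(\epsilon A_tv(s))
$$
lies in $W$. As $\epsilon\to0$, its area tends to the flux of $k_t$ through $c$. One end of it is the loop $c_\epsilon=\exp(\epsilon v)$. The other end is within $C^1$-distance $O(\epsilon^2)$ of $\psi(c_\epsilon)$, and lies at distance of order $\epsilon$ from $C$. So we can extend the cylinder, inside $W$, to one from $c_\epsilon$ to $\psi(c_\epsilon)$, changing its area by $O(\epsilon^2)$.

Write $\omega=d\lambda$ on $W$. By Stokes' theorem, the area of the extended cylinder is, up to sign,
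$$
\int_{c_\epsilon}(\psi^*\lambda-\lambda).
$$
This vanishes, because $\psi^*\lambda-\lambda$ is closed and $H^1(W;\R)=0$. The claim follows.

A symplectic isotopy with zero flux is homotopic, with fixed endpoints, to a Hamiltonian one \cite[Ch.\ 10]{MS17}. So we may assume that $k_t$ is Hamiltonian. Extend it to a Hamiltonian isotopy $\Theta_t$ of $X$, by Lemma \ref{lem:extension}(2). The path $\Theta_t^{-1}\psi$ preserves $C$, and ends at a map $\psi'$ which fixes $C$ pointwise.

The automorphisms $(d\Theta_t\vert_\nu)^{-1}A_t$ cover the identity of $C$, and join the identity to $B=d\psi'\vert_\nu$. Dividing by the square roots of their determinants, we get a path $B_t$ of symplectic automorphisms of $\nu$ from the identity to $B$.

\smallskip

\emph{Step 3: fixing a neighborhood of $C$.} Work in the tubular neighborhood, and let $m_r$ be fiberwise multiplication by $r$. Consider the linear maps $B_t$, followed by the maps $m_r^{-1}\psi'm_r$ for $r\in(0,1]$, which tend smoothly to $B$ as $r\to0$. Together they give a path $g_s$ of germs of diffeomorphisms along $C$, from the identity to $\psi'$. Each $g_s$ fixes $C$ pointwise, and $g_s^*\omega=\omega$ at all points of $C$.

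Apply Moser's argument near $C$, using the radial primitive of $g_s^*\omega-\omega$. It corrects the $g_s$ to a smooth path of symplectic germs fixing $C$ pointwise. It does not alter the endpoints, where this primitive is zero.

The vector fields generating the corrected path vanish on $C$. The corresponding closed $1$-forms are therefore exact on a tubular neighborhood. Cutting off their primitives, we obtain a Hamiltonian isotopy $\Xi_s$ of $X$ which fixes $C$, with $\Xi_1=\psi'$ near $C$. The path $\Xi_s^{-1}\psi'$ preserves $C$ and ends in $G$. This completes the proof.
\end{proof}

\end{document}
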